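\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\HH{\mathscr H}
\def\KK{\mathscr K}
\def\F{\mathcal F}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\DD{\mathcal D}
\def\U{\mathcal U}
\def\e{\epsilon}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Ultrapowers of $q$-Gaussian algebras]{Hypercontractivity and the ultrapowers of $q$-Gaussian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<|q|<1$. We prove that every ultrapower of the $q$-Gaussian factor $\Gamma_q(\HH)$ has trivial fundamental group, provided the dimension of $\HH$ is large or infinite. In particular, there is a II$_1$ factor which is not elementarily equivalent to its algebra of $2\times2$ matrices. The ultrapowers also determine $\dim\HH$, and in infinite dimensions they determine $q$. The first-order property which separates these factors comes from hypercontractivity of the $q$-Ornstein--Uhlenbeck semigroup.
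\end{abstract}

\maketitle

\section{Introduction}

In 1991, Bo\.zejko and Speicher \cite{BSp} associated to each real Hilbert space $\HH$ and each $q\in(-1,1)$ a family of operators lying between the Fermion and Boson fields. These generate a tracial von Neumann algebra $\Gamma_q(\HH)$, see \cite{BKS}. It is a II$_1$ factor once $\dim\HH\ge2$ \cite{R}, and it is a free group factor when $q=0$. Much of Gaussian analysis survives the deformation. The basic example is Biane's extension \cite{B} of the hypercontractivity theorems of Nelson and of Carlen and Lieb.

\begin{theorem}[Biane, 1997]\label{Biane}
Let $N$ be the number operator of $\Gamma_q(\HH)$, and let $1<p\le r<\infty$. Then
\[ \|e^{-sN}y\|_r\le\|y\|_p\quad\text{whenever}\quad e^{-2s}\le\frac{p-1}{r-1}. \]
\end{theorem}

Kemp \cite{K} proved a holomorphic counterpart, from $L^2$ to $L^r$ for even $r$. In neither theorem does the time to contraction depend on $q$ or on $\dim\HH$, and Kemp remarked that the isomorphism classes of the algebras themselves were not understood. Guionnet and Shlyakhtenko \cite{GS} later showed that $\Gamma_q(\R^d)\cong\Gamma_0(\R^d)$ when $|q|$ is small in terms of $d$, while Caspers \cite{C} showed that $\Gamma_q(\ell^2)\not\cong\Gamma_0(\ell^2)$ for $q\ne0$. The infinite-dimensional case was recently completed in \cite{DY}; see also \cite{I}.

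\begin{theorem}[Ding, Yang, 2026]\label{DY}
The factors $\Gamma_q(\ell^2)$, $-1<q<1$, are pairwise non-isomorphic.
\end{theorem}

At $q=0$, on the other hand, it has been announced that all the interpolated free group factors are isomorphic \cite{O}.

\medskip

There is a much coarser way to compare factors. Two II$_1$ factors are \emph{elementarily equivalent}, written $P\equiv Q$, if $P^\U\cong Q^\U$ for some ultrafilter $\U$ on some set. By the Keisler--Shelah theorem this means that they have the same first-order theory, and nothing changes if two different ultrafilters are allowed \cite{FHS}. Every theory contains continuum many separable factors, and telling theories apart is hard. A continuum of theories was found in \cite{BCI}, and two theories of factors without property Gamma in \cite{CIK}. Peterson has since used deformation/rigidity arguments to separate further theories of such factors (we quote this work from memory).

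\medskip

A basic question in this subject is whether a factor is always elementarily equivalent to its amplifications $P^t$, and in particular to $M_2(P)$. Equivalently, one asks whether the \emph{first-order fundamental group} $\{t>0\,;\,P^t\equiv P\}$ can be a proper subgroup of $\R_+$; see \cite{FHS,GH,GP}. Separable factors with trivial fundamental group have been known since Popa's work \cite{P2}, but to our knowledge the first-order question has remained open. Our main result answers it.

\begin{theorem}\label{Main}
For $0<|q|<1$ there is an integer $d(q)$ such that, if $d(q)\le\dim\HH\le\infty$, then
\[ \Gamma_q(\HH)\equiv\Gamma_q(\KK)^t\quad\text{iff}\quad t=1\text{ and }\dim\KK=\dim\HH. \]
In particular, every ultrapower of $\Gamma_q(\HH)$ has trivial fundamental group, as does every factor elementarily equivalent to $\Gamma_q(\HH)$.
\end{theorem}

(Here and below, $\HH$ and $\KK$ are separable real Hilbert spaces of dimension at least $2$.) We deduce Theorem \ref{Main} from a statement in which the parameter may vary as well.

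\begin{theorem}\label{Main2}
Let $0<q_0\le q_1<1$ and $\gamma>0$. There is an integer $d_0$ with the following property. If $q_0\le|q|\le q_1$, $|q'|\le q_1$, $d_0\le\dim\HH\le\infty$, and $\Gamma_q(\HH)\equiv\Gamma_{q'}(\KK)^t$, then
\[ \dim\KK=\dim\HH,\qquad |q-q'|\le\gamma,\qquad \min(t,1/t)\ge1-\gamma. \]
Consequently the factors $\Gamma_q(\ell^2)^t$, for $0<|q|<1$ and $t>0$, have pairwise non-isomorphic ultrapowers, and none of them is elementarily equivalent to an interpolated free group factor.
\end{theorem}

Thus Theorem \ref{DY} persists after passing to ultrapowers. Our proof gives no explicit value of $d_0$, and in finite dimensions it determines $q$ only up to the error $\gamma$.

\medskip

The link with hypercontractivity is as follows. If $X_1,\ldots,X_d$ are standard generators, the map $y\mapsto\frac1d\sum X_jyX_j$ is close to $q^N$; this observation underlies the factoriality proofs in \cite{BKS,Sn}. Theorem \ref{Biane} therefore becomes a first-order statement about a finite tuple, and such a tuple must exist in every elementarily equivalent factor. We show that hypercontractivity, together with an approximate commutation relation, is enough to locate the tuple. We use the malleable deformation of $\Gamma_q$ studied by Avsec \cite{A}. The plan of doubling the deformation parameter and then factoring the resulting intertwiner comes from Popa's spectral gap rigidity \cite{P3}. In our setting all relations hold only approximately, and there is no bound on the number of doublings, so the error has to be reduced at every step.

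\medskip

Section \ref{systems} introduces the first-order property and states the rigidity theorem for it. In Section \ref{words} we estimate the action of the Ornstein--Uhlenbeck semigroup on long words in an arbitrary tuple. Section \ref{rigidity} proves the rigidity theorem, and Section \ref{ultrapowers} deduces Theorems \ref{Main} and \ref{Main2}.

\section{The $q$-Fock space and hypercontractive systems}\label{systems}

We first collect the facts about $\Gamma_q$ that we need. We then isolate three properties of its generators which pass to elementarily equivalent factors, and show how to improve a tuple having these properties by a small perturbation.

\subsection{The algebra $\Gamma_q$}

Let $\F=\bigoplus_n\F_n$ be the $q$-Fock space over $\HH$, with vacuum $\Omega$, and let $c(h)$ and $b(h)$ be the left and right creation operators. The algebra $\Gamma_q(\HH)$ is generated by the operators $x(h)=c(h)+c(h)^*$. Its trace $\tau_q$ is the vacuum state, and we identify $L^2(\Gamma_q(\HH))$ with $\F$. Right multiplication by $x(h)$ is then $b(h)+b(h)^*$. With the convention $0^0=1$,
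\begin{equation}\label{relations}
\begin{gathered}
c(g)^*c(h)-qc(h)c(g)^*=(g,h),\\
[c(g),b(h)]=0,\qquad [c(g)^*,b(h)]=(g,h)q^N.
\end{gathered}
\end{equation}
We use three further standard facts.
\begin{itemize}
\item[(F1)] \cite[Theorem 2.1]{Bo} The concatenation maps $U_n\colon\F\otimes\F_n\to\F$ and $V_n\colon\F_n\otimes\F\to\F$ have norm at most $C_q^{1/2}$, where $C_q=\prod_{k\ge1}(1-|q|^k)^{-1}$. In particular, $\|\sum c(e_j)c(e_j)^*\|\le C_q$ for orthonormal $e_j$, and likewise for $b$.
\item[(F2)] \cite{BKS,EP} Each tensor $h_1\otimes\cdots\otimes h_n$ is an element of $\Gamma_q(\HH)$, called a Wick word. Left (resp.\ right) multiplication by it is a linear combination of products in which each letter occurs once, as a left (resp.\ right) creation or annihilation operator, with the creation operators standing to the left. The trace of a product of Wick words is a sum over the pairings of their letters which join no two letters of the same word. Each pairing is weighted by the inner products of its pairs, and by $q$ for each crossing.
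\item[(F3)] \cite{BKS} A contraction of real Hilbert spaces, applied letter by letter, induces a unital trace-preserving completely positive map. An isometry induces an embedding.
\end{itemize}

\begin{lemma}\label{average}
Let $k_1,\ldots,k_d\in\HH$ and $G=\frac1d\sum_j(\cdot,k_j)k_j$. The operator $y\mapsto\frac1d\sum_jx(k_j)yx(k_j)$ on $\F$ differs from $\Tr(G)q^N$ by at most $4C_q(\|G\|\Tr G)^{1/2}$ in norm.
\end{lemma}

\begin{proof}
The operator depends only on $G$. Let $G$ have eigenvalues $\lambda_i$ and orthonormal eigenvectors $e_i$, and put $c_i=c(e_i)$, $b_i=b(e_i)$. By \eqref{relations}, the difference is $\sum\lambda_i(c_ib_i+c_ib_i^*+b_ic_i^*+c_i^*b_i^*)$. Apply $\|\sum y_iz_i\|\le\|\sum y_iy_i^*\|^{1/2}\|\sum z_i^*z_i\|^{1/2}$ and (F1) to the first three sums. The fourth is the adjoint of the first.
\end{proof}

For a unit vector $e\in\R^l$, let $\iota_e\colon\Gamma_q(\KK)\to\Gamma_q(\KK\otimes\R^l)$ be the embedding induced by $k\mapsto k\otimes e$. We use the same symbol for the isometry of $L^2$-spaces, so that $\iota_f^*\iota_e=(e,f)^N$. For the standard basis vectors $e_1,e_2,e_3$ we write $\iota_1,\iota_2,\iota_3$. Let $\Gamma_{ij}$ be the algebra generated by the ranges of $\iota_i$ and $\iota_j$, and $E_{ij}$ the conditional expectation onto it.

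\begin{lemma}\label{triangle}
For $u\in\Gamma_{12}$, the operator $F_u=\iota_2^*u\iota_1$ on $L^2(\Gamma_q(\KK))$ satisfies
\[ \|F_u\|\le\|u\|_2,\qquad \|E_{23}(uv)\|_2\le\|F_u\|\,\|v\|_2\quad\text{for all }v\in\Gamma_{13}. \]
\end{lemma}

\begin{proof}
For $v\in\Gamma_{13}$ and $w\in\Gamma_{23}$, set $F_v=\iota_1^*v\iota_3$ and $F_w=\iota_3^*w\iota_2$. Suppose first that $u,v,w$ are Wick words, each of whose letters lies in some $\KK\otimes e_i$; call $i$ its colour. In a pairing which contributes to $\tau_q(uvw)$, colour $1$ joins $u$ to $v$, colour $3$ joins $v$ to $w$, and colour $2$ joins $u$ to $w$. A pair of colour $1$ crosses a pair of colour $2$ exactly when its letter in $u$ comes first, and similarly for the other colours.

Let $\tilde u$ be $u$ with its letters of colour $2$ moved to the front, multiplied by $q$ for each transposition used. Define $\tilde v$ and $\tilde w$ likewise, moving colours $1$ and $3$ respectively. Then $\tau_q(uvw)=\tau_q(\tilde u\tilde v\tilde w)$. We have $\tilde u=\iota_2(u_2)\iota_1(u_1)$, $\tilde v=\iota_1(v_1)\iota_3(v_3)$ and $\tilde w=\iota_3(w_3)\iota_2(w_2)$, so
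\[ \tau_q(uvw)=\tau_q(u_1v_1)\tau_q(v_3w_3)\tau_q(w_2u_2)=\Tr(F_{\tilde u}F_{\tilde v}F_{\tilde w}). \]
The case where $v$ has only colour $1$ and $w$ only colour $2$ shows that $F_u=F_{\tilde u}$, and that $\tilde u$ is the orthogonal projection of $u$ onto the closed span of the products $\iota_2(y)\iota_1(z)$. On that span, $u\mapsto F_u$ is an isometry into the Hilbert--Schmidt class. By linearity and Kaplansky's theorem, we conclude that for all $u,v,w$,
\[ \tau_q(uvw)=\Tr(F_uF_vF_w),\qquad \|F_u\|_{HS}\le\|u\|_2, \]
with the same bound for $v$ and $w$. Now take the supremum over $\|w\|_2\le1$.
\end{proof}

\subsection{Hypercontractive systems}

Let $(P,\tau)$ be a tracial von Neumann algebra. We regard $d$-tuples as elements of $P\otimes\C^d$, with the uniform probability measure on the indices; thus $\|Y\|_2^2=\frac1d\sum\|Y_j\|_2^2$. For self-adjoint tuples $Y,Z$, put
\[ T_{Y,Z}\,y=\frac1d\sum_jY_jyZ_j,\qquad T_Y=T_{Y,Y},\qquad \sigma(Y)=\Big\|\frac1d\sum_jY_j\otimes Y_j^{op}\Big\|_{\min}. \]
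The operator $T_{Y,Z}$ is self-adjoint on $L^2(P)$. If $T_Y1\le1$ and $T_Z1\le1$, it is a contraction on every $L^p(P)$. Writing $y=|y^*|^{1/2}v|y|^{1/2}$ with $v$ unitary, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|(T_{Y,Z}y,y)|\le(T_Y|y^*|,|y^*|)^{1/2}\,(T_Z|y|,|y|)^{1/2}.
\end{equation}

Fix $q_1<1$. From now on all deformation parameters have modulus at most $q_1$, and $C$ denotes constants depending only on $q_1$. Put $R=2C_{q_1}^{1/2}$ and $\nu=1+q_1^2<2$. A {\bf $(q,\e)$-system} in a II$_1$ factor $Q$ is a self-adjoint tuple $X$, of any length $d$, with $\|X_j\|_\infty\le R$ and with the following properties.
\begin{itemize}
\item[(S1)] $\|T_Xy-\tau(y)\|_2\le|q|\,\|y-\tau(y)\|_2+\e\|y\|_\infty$ for all $y\in Q$.
\item[(S2)] $\|T_Xy\|_2\le\|y\|_\nu+\e\|y\|_\infty$ for all $y\in Q$.
\item[(S3)] The matrix $B$ with entries $B_{ij}=\frac1d(X_jX_i-qX_iX_j)$ has $\|B\|_4\le\e$, with respect to the unnormalized trace $\Tr\otimes\tau$.
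\end{itemize}

\begin{proposition}\label{existence}
If $e_1,\ldots,e_d\in\HH$ are orthonormal, then $X_j=x(e_j)$ defines a $(q,Cd^{-1/4})$-system in $\Gamma_q(\HH)$, and $\|T_X-q^N\|\le Cd^{-1/2}$.
\end{proposition}

\begin{proof}
The last assertion is Lemma \ref{average}. It implies (S1), and together with Theorem \ref{Biane} it implies (S2). By \eqref{relations},
\[ dB_{ij}=(c_jc_i-qc_ic_j)+(c_j^*c_i^*-qc_i^*c_j^*)+(1-q^2)c_jc_i^*+(1-q)\delta_{ij}. \]
Note that the term $c_ic_j^*$ has cancelled. Matrices with $(i,j)$ entry $y_iz_j$ or $z_jy_i$ have norm at most $\|\sum y_i^*y_i\|^{1/2}\|\sum z_jz_j^*\|^{1/2}$. Hence $\|B\|_\infty\le Cd^{-1/2}$ by (F1). Since $\|B\|_2\le2R^2$, (S3) follows.
\end{proof}

The heart of the paper is the following partial converse.

\begin{theorem}\label{local}
For all $q_0,\gamma>0$ there is an $\e>0$ such that the following holds. Let $|q|\ge q_0$, and let $X$ be a $(q,\e)$-system in $\Gamma_{q'}(\KK)^t$.
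\begin{enumerate}
\item[(i)] We have $|q'|\ge|q|-\gamma$ and $\dim\KK\ge1/\gamma$.
\item[(ii)] Suppose also that $|q'|\le|q|+\e$ and $t\le1$, so that $X$ lies in a corner of $\Gamma_{q'}(\KK)$. Then $t\ge1-\gamma$, $|q-q'|\le\gamma$, and there is a unitary $u\in\Gamma_{q'}(\KK)$ with
\[ \|T_{uXu^*}y-(q')^Ny\|_2\le\gamma\|y\|_\infty\quad\text{for all }y\in\Gamma_{q'}(\KK). \]
\end{enumerate}
\end{theorem}

\subsection{Removing small projections}\label{cleaning}

Condition (S2) says nothing about elements of very small support. We now show that these can be controlled after discarding a small corner.

Fix a free ultrafilter $\omega$ on $\mathbb N$; all limits in $n$ are taken along $\omega$. Given tracial von Neumann algebras $P_n$, the Hilbert space ultraproduct of the $L^2(P_n)$ contains $L^2(\prod_\omega P_n)$. We call the vectors in this subspace \emph{regular}, and those orthogonal to it \emph{singular}. Testing against polar parts shows that $(y_n)$ is singular iff $\|y_n\|_1\to0$, and then $\|y_n\|_\nu\to0$ by H\"older's inequality. A sequence of self-adjoint operators which are contractive on both $L^2$ and $L^\infty$ preserves the regular vectors, and hence also the singular ones.

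\begin{proposition}\label{clean}
Let $X^n$ be $(q_n,\e_n)$-systems in separable II$_1$ factors $Q_n$, with $\e_n\to0$. After changing $X^n$ by $o(1)$ in $\|\cdot\|_2$, and replacing $\e_n$ by another null sequence, we may assume that $T_{X^n}1\le1$, that $(T_{X^n})$ annihilates the singular vectors, and that $\sigma(X^n)\to0$.
\end{proposition}

\begin{proof}
We drop the index $n$. Conditions (S1)--(S3) are stable under perturbations which are small in $\|\cdot\|_2$ and respect the bound $R$, uniformly in $d$. For (S3), note that $\|B\|_\infty\le2R^2$ and that $B$ changes little in $\|\cdot\|_2$. By (S1), $\|T_X1-1\|_2\le\e$. So we can arrange $T_X1\le1$ by compressing $X$ to the spectral projection $1_{[0,1+\sqrt\e]}(T_X1)$ and dividing by $(1+\sqrt\e)^{1/2}$. Write $T=T_X$ for the new tuple, and $\e>0$ for the new error.

Let $a=1/\nu-1/2>0$. By (S2), every projection $f$ with $\tau(f)\ge\e$ satisfies
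\begin{equation}\label{large}
(Tf,f)\le(\tau(f)^a+\sqrt\e)\,\tau(f).
\end{equation}
Put $\eta=(3\e)^a+\sqrt\e$, and call $f$ \emph{bad} if $(Tf,f)\ge\eta\tau(f)$. Since $T$ is a positive map, an orthogonal sum of bad projections is bad. By Zorn's lemma there is a projection $f_0$ which is maximal among bad projections of trace at most $2\e$. By \eqref{large}, $\tau(f_0)<\e$. By maximality, $g=1-f_0$ dominates no nonzero bad projection of trace at most $\e$. Thus
\begin{equation}\label{expansion}
(Tf,f)\le(\tau(f)^a+\eta)\,\tau(f)\quad\text{for all projections }f\le g.
\end{equation}

We claim that $gXg$ has the required properties. For the second one, we must show that $(Ty,y)\to0$ for singular $y=gyg$. By \eqref{CS} we may take $y\ge0$. Since $\|\min(y,1)\|_2^2\le\|y\|_1$, we may replace $y$ by $(y-1)_+$, whose support has trace at most $\|y\|_1$. Write $y=\int_0^\infty f_s\,ds$, where $f_s=1_{(s,\infty)}(y)$. By \eqref{expansion}, there are numbers $\theta\to0$ such that
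\[ (Tf_s,f_{s'})\le\min\big(\theta^2\tau(f_s),\tau(f_{s'})\big)\quad\text{for }s<s'. \]
Use the first bound when $s>\theta s'$, and the second otherwise. Since $\int2s\,\tau(f_s)\,ds=\|y\|_2^2$, this Cheeger-type argument gives $(Ty,y)\le2\theta\|y\|_2^2\to0$.

Finally, by Popa's local quantization principle \cite[A.1.2]{P1}, for each fixed $n$ there is a net of nonzero projections $f\in Q$, with $\tau(f)\to0$, such that $\|fzf-\tau(z)f\|_2/\|f\|_2\to0$ for every $z\in Q$. Given a finite sum $\zeta=\sum z_i\otimes z_i'$, put $y=\tau(f)^{-1/2}\sum z_ifz_i'$. Along the net, $\|y\|_1\to0$, $\|y\|_2\to\|\zeta\|_2$, and $(T_{gXg}y,y)$ tends to the corresponding quadratic form of $\zeta$ in $L^2(Q)\otimes L^2(Q)$. Hence $\lim\sigma(gXg)$ is at most the norm of $T_{gXg}$ on singular vectors, which is $0$.
\end{proof}

\section{The Ornstein--Uhlenbeck semigroup on long words}\label{words}

In this section $M=M_m(\C)\otimes\Gamma_q(\KK)$, with any normalization $\tau$ of its trace. The maps $N$ and $\iota_e$ act trivially on $M_m(\C)$. Let $X\in M^d$ be an arbitrary self-adjoint tuple with $T_X1\le1$. We introduce a function which measures how quickly the degree of a word in $X$ grows with its length, and show that it controls all the operators $T_{\iota_eX,\iota_fX}$.

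\subsection{The function $\rho_X$}

For a word $w=(j_1,\ldots,j_k)$, let $X_w=X_{j_1}\cdots X_{j_k}$. For $0<r\le1$, define
\[ \mu_k(r)=d^{-k}\sum_{|w|=k}(r^NX_w,X_w),\qquad \rho_X(r)=\limsup_{k\to\infty}\mu_k(r)^{1/k}. \]
Each $\mu_k$ is a power series with non-negative coefficients, and $\mu_k(1)\le\tau(1)$. So $\rho_X$ is non-decreasing, $\rho_X(1)\le1$, and by H\"older's inequality
\begin{equation}\label{convex}
\rho_X(r^\theta s^{1-\theta})\le\rho_X(r)^\theta\rho_X(s)^{1-\theta},\qquad0<\theta<1.
\end{equation}
The next proof uses an analog of the uniformly bounded representations of free groups constructed by Pytlik and Szwarc \cite{PS}.

\begin{proposition}\label{small r}
We have $\rho_X(r)\le C(\sigma(X)+r)$. If $r^2\dim\KK<1$, then $\rho_X(r)\le\sigma(X)$.
\end{proposition}

\begin{proof}
For the first claim we may assume $r\le1/(4C_q)$. On $\F\otimes\F$, define
\[ S_n=(U_n\otimes1)(1\otimes V_n^*),\qquad S=\sum_{n\ge0}r^nS_n. \]
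Here $S_0=1$, and (F1) gives $\|S-1\|\le2C_qr\le\frac12$. Write $c=c(h)$ and $b=b(h)$. Each $S_n$ commutes with $c\otimes1$. From the identities $c^*U_n=U_n(c^*\otimes1)+U_{n-1}(q^N\otimes c^*)$ and $V_n(c\otimes1)=cV_{n-1}$, we get
\[ (c^*\otimes1)S_n=S_n(c^*\otimes1)+S_{n-1}(q^N\otimes c^*). \]
Let $\pi_0$ be the left action of $\Gamma_q(\KK)$ on the first factor, and $\pi_0'$ the right action on the second. Let $S'$ be the mirror image of $S$, obtained by reversing all words and exchanging the two factors. Then $\pi=S^{-1}\pi_0(\cdot)S$ and $\pi'=S'^{-1}\pi_0'(\cdot)S'$ satisfy
\[ \pi(x(h))=(c+c^*)\otimes1+rq^N\otimes c^*,\qquad \pi'(x(h))=1\otimes(b+b^*)+rb^*\otimes q^N. \]
In the commutator $[\pi(x(g)),\pi'(x(h))]$, the two terms of order $r$ are $\pm r(g,h)q^N\otimes q^N$ by \eqref{relations}, and they cancel. The term of order $r^2$ vanishes because $c^*q^N=q\,q^Nc^*$ and $b^*q^N=q\,q^Nb^*$. By weak continuity, $\pi$ and $\pi'$ have commuting ranges.

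Now $S'$ is the identity on $\Omega\otimes\F$, and $S^*$ fixes $\Omega\otimes\Omega$. Therefore
\[ (\pi(y)\pi'(z)\Omega\otimes\Omega,\Omega\otimes\Omega)=(S(\Omega\otimes z),y^*\otimes\Omega)=\tau_q(y\,r^Nz). \]
Tensoring with the left and right actions of $M_m(\C)$ on $L^2(M_m(\C))$, we extend all four actions to $M$. It follows that $\mu_k(r)$ is a fixed matrix coefficient of $\hat T^k$, where
\[ \hat T=\frac1d\sum_j\pi(X_j)\pi'(X_j)=S^{-1}\Big(\frac1d\sum_j\pi_0(X_j)\,SS'^{-1}\,\pi_0'(X_j)\Big)S'. \]
Since $T_X1\le1$, the bracket has norm at most $\sigma(X)+\|SS'^{-1}-1\|$. Thus $\rho_X(r)\le\|\hat T\|\le C(\sigma(X)+r)$.

If $r^2\dim\KK<1$, then $r^N$ is Hilbert--Schmidt. In that case $\mu_k(r)$ is the inner product of $d^{-k}\sum X_w\otimes X_w^*$ with a fixed vector in $L^2(M)\otimes L^2(M)$, and so it is $O(\sigma(X)^k)$.
\end{proof}

\subsection{The deformed bimodules}

Let $e,f\in\R^l$ be unit vectors, possibly equal. Call a letter \emph{parallel} if it lies in $\KK\otimes\mathrm{span}\{e,f\}$, and \emph{transverse} if it is orthogonal to this space. Then
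\[ L^2(M_m(\C)\otimes\Gamma_q(\KK\otimes\R^l))=\bigoplus_{j\ge0}\LL_j, \]
where $\LL_j$ is the closed span of the matrix multiples of Wick words with $j$ transverse letters and all other letters parallel. Each $\LL_j$ is a left $\iota_e(M)$-module and a right $\iota_f(M)$-module.

\begin{proposition}\label{bimodule}
Let $T=T_{\iota_eX,\iota_fX}$ and $0<r\le1$.
\begin{enumerate}
\item[(a)] If $|q|^j|(e,f)|\le r$, then $\|T|_{\LL_j}\|\le\rho_X(r)$.
\item[(b)] If $(e,f)=r$ and $\rho_X(r)>0$, then $\rho_X(r)$ lies in the spectrum of $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi$ be one of the spanning vectors of $\LL_j$. Then
\[ (T^k\xi,\xi)=d^{-k}\sum_{|w|=k}(\Phi X_w,X_w),\quad\text{where}\quad\Phi y=\iota_f^*(\xi^*\iota_e(y)\xi). \]
The matrix part of $\xi$ contributes a bounded operator commuting with $N$, and we suppress it. Expand left multiplication by $\xi^*$ and right multiplication by $\xi$ as in (F2), and use \eqref{relations} to move all annihilation operators to the right. The result is a finite linear combination of terms $A_1^*q^{iN}A_2$. Here $A_1,A_2$ are products of annihilation operators, and $i$ is the number of letters of $\xi$ which have been contracted with letters of $\xi^*$.

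If $A_1$ or $A_2$ contains a transverse letter, the term vanishes when placed between $\iota_f^*$ and $\iota_e$. So only terms with $i\ge j$ survive. Each of these takes the form $A_3^*(q^i(e,f))^NA_4$, where $A_3,A_4$ are products of annihilation operators over $\KK$. These are bounded and lower the degree by a fixed amount. Hence $|(\Phi y,y)|\le C_{\xi,r}(r^Ny,y)$, and so $|(T^k\xi,\xi)|\le C_{\xi,r}\mu_k(r)$. The spectral measure of $T$ at $\xi$ is therefore supported in $[-\rho_X(r),\rho_X(r)]$. Such vectors $\xi$ are total in $\LL_j$, which proves (a).

For (b), the spectral measure of $T$ at the vector $1$ has moments $\mu_k(r)$. Its support thus has radius $\rho_X(r)$. It contains the right endpoint, since the odd moments are non-negative.
\end{proof}

\section{Deformation and rigidity}\label{rigidity}

We now prove Theorem \ref{local}. Arguing by contradiction, it suffices to consider a sequence of $(q_n,\e_n)$-systems $X^n$ in $\Gamma_{q_n'}(\KK_n)^{t_n}$, with $\e_n\to0$, and to show that the conclusions hold with $\gamma\to0$ along $\omega$. The conclusions are insensitive to small perturbations, so we assume that the $X^n$ are as in Proposition \ref{clean}. Put $q=\lim q_n\ne0$ and $q'=\lim q_n'$. We usually suppress the index $n$.

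\subsection{The limiting objects}

Realize the amplification as $Q=pMp$, where $M=M_m(\C)\otimes\Gamma_{q_n'}(\KK)$ and $m=1$ if $t\le1$. We use the trace $\tau=t^{-1}\Tr\otimes\tau_{q_n'}$, so that $\tau(p)=1$. Let $\rho(r)=\lim\rho_{X^n}(r)$. This function satisfies \eqref{convex}, and $\rho(r)\le Cr$ by Proposition \ref{small r}. Hence $\rho(r)\le\rho(r^k)^{1/k}\le C^{1/k}r$ for every $k$, and so
\begin{equation}\label{Schwarz}
\rho(r)\le r.
\end{equation}
Set $\kappa=\rho(|q'|)$, with the convention $\rho(0)=0$.

\medskip

Let $\tilde M=M_m(\C)\otimes\Gamma_{q_n'}(\KK\otimes\R^2)$, identify $M$ with $\iota_1(M)$, and put $P=p\tilde Mp$. Rotation of $\R^2$ through the angle $s$ induces an automorphism $\alpha_s$ of $\tilde M$. The reflection $e_2\mapsto-e_2$ induces an automorphism $\beta$, which fixes $M$ and satisfies $\beta\alpha_s=\alpha_{-s}\beta$. We call $y$ \emph{odd} if $\beta y=-y$. Define
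\[ \OO(s)=\{v\alpha_s(X)v^*\,;\,v\in\tilde M,\ v^*v=\alpha_s(p),\ vv^*=p\}. \]
This is a single orbit under the unitary group of $P$, and $\beta\OO(s)=\OO(-s)$. If $Y=v\alpha_s(X)v^*$, then $\Theta_Y=v\alpha_s(\cdot)v^*$ is an automorphism of $P$ which sends $X$ to $Y$, and each $\OO(s')$ onto $\OO(s+s')$. So the $\|\cdot\|_2$-distance between $\OO(s')$ and $\OO(s+s')$ is
\[ \Delta_n(s)=\inf\{\|Y-X\|_2\,;\,Y\in\OO(s)\}. \]
For fixed $n$ we have $\Delta_n(s)\to0$ as $s\to0$, because $\alpha_s(p)$ is conjugate to $p$ by unitaries tending to $1$ in $\|\cdot\|_2$.

Left multiplication by $v^*$ identifies $T_{Y,X}$ with the restriction of $T_{\alpha_sX,X}$ to $\alpha_s(p)L^2(\tilde M)p$, and the latter operator vanishes on the orthogonal complement. Thus Proposition \ref{bimodule} applies to $T_{Y,X}$. It also shows that, in the limit, $T_X$ has norm at most $\kappa$ on $L^2(P)\ominus L^2(Q)$, and in particular on odd vectors.

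\medskip

Form the ultraproducts $\PP=\prod_\omega P_n$ and $\DD=\prod_\omega(P_n\otimes\C^{d_n})$, so that $\PP\subset\DD$. A \emph{copy} of $X$ at angle $(s_n)$ is a sequence $Y^n\in\OO(s_n)$. It defines a self-adjoint element $Y\in\DD$ with $\|Y\|_2=1$. For copies $Y,Z$, the operator $T_{Y,Z}$ acts on $L^2(\PP)$, and coordinatewise on $L^2(\DD)$.

Split $T_X$ along $L^2(Q)$ and its complement, and transport the result by $\Theta_Y$. We find that every copy $Y$ satisfies $T_Y1=1$ and, for $y\in L^2(\PP)$,
\begin{align}
\|T_Yy-\tau(y)\|_2&\le q_1\|y-\tau(y)\|_2,\label{gap}\\
\|T_Yy\|_2&\le\|y\|_\nu+\kappa\|y\|_2.\label{hyp}
\end{align}
In the same way, $T_Y$ has norm at most $\kappa$ on singular vectors, and by \eqref{CS} so does $T_{Y,Z}$. By Proposition \ref{bimodule}(a) and \eqref{Schwarz},
\begin{equation}\label{right angle}
T_{Y,Z}=0\text{ and }(Y,Z)=(T_{Y,Z}1,1)=0\quad\text{if the angles differ by }\pi/2.
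\end{equation}

\begin{lemma}\label{D}
Let $Y,Z$ be copies of $X$. Put $T=T_{Y,Z}$, and define $D\colon L^2(\PP)\to L^2(\DD)$ by $D\xi=Y\xi-\xi Z$.
\begin{enumerate}
\item[(a)] $\|D\xi\|_2^2=2((1-T)\xi,\xi)$. In particular, $\|D\|\le2$.
\item[(b)] $T(Y\xi)=qY\,T\xi$ and $T(\xi Z)=q(T\xi)Z$. In particular, $TD=qDT$.
\item[(c)] $\big\||\xi|-\tau(|\xi|)\big\|_2\le(1-q_1)^{-1/2}\|D\xi\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $T_Y1=T_Z1=1$. For (b) we may take $\xi$ bounded and work at level $n$. Let $B$ be the matrix of (S3) for $Y$, and let $V$ be the column with entries $d^{-1/2}\xi Z_j$. Then $T(Y_i\xi)-q_nY_iT\xi=\sum_jB_{ij}\xi Z_j$, and $V^*V\le\|\xi\|_\infty^2$. Hence
\[ \|T(Y\xi)-q_nYT\xi\|_2=\|BV\|_2\le\|B\|_4\|V\|_4\le\e_n\|\xi\|_\infty. \]
The second identity follows by taking adjoints. For (c), by \eqref{CS} and \eqref{gap},
\[ 2(T\xi,\xi)\le\|\xi\|_2^2+(T_Z|\xi|,|\xi|)\le2\|\xi\|_2^2-(1-q_1)\big\||\xi|-\tau(|\xi|)\big\|_2^2. \]
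Now apply (a).
\end{proof}

\subsection{Doubling the angle}

If $Y$ and $Z$ are close to $X$ only in $\|\cdot\|_2$, then $T_{Y,Z}$ need not be close to $T_X$ in operator norm. Hypercontractivity provides a substitute.

\begin{lemma}\label{odd}
Let $k\ge1$ and $\kappa_1>\kappa$. If $\delta>0$ is small enough, then all copies $Y,Z$ with $\|Y-X\|_2\le\delta$ and $\|Z-X\|_2\le\delta$ satisfy
\[ \|T_{Y,Z}^ky\|_2\le\kappa_1^k\|y\|_2\quad\text{for all odd }y\in\DD. \]
\end{lemma}

\begin{proof}
It is enough to treat $y\in\PP$. Indeed, the inequality then holds at level $n$ with an error tending to $0$ uniformly on the odd part of the unit ball, and so it may be applied to each coordinate.

If the claim fails, there are copies $Y^{(i)},Z^{(i)}$ converging to $X$ and odd unit vectors $y_i\in L^2(\PP)$ which violate it. Pass to the Hilbert space ultrapower of $L^2(\PP)$, and let $T=(T_{Y^{(i)},Z^{(i)}})$. Both $T$ and $\beta$ respect the splitting of Section \ref{cleaning}, so the regular and singular parts of $(y_i)$ are odd. On regular vectors $T$ agrees with $T_X$, which commutes with $\beta$ and has norm at most $\kappa$ on odd vectors. On singular vectors $\|T\|\le\kappa$, by \eqref{CS} and \eqref{hyp}. So $\|T^k(y_i)\|\le\kappa^k$, a contradiction.
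\end{proof}

\begin{proposition}\label{lower}
We have $\kappa\ge|q|$.
\end{proposition}

\begin{proof}
Suppose $\kappa<\kappa_1<|q|$. Let $k$ be an integer, to be chosen in terms of $\kappa_1/|q|$ and $q_1$. Take $\delta$ as in Lemma \ref{odd}, with $2k\delta^2\le\frac12$. By \eqref{right angle}, $\Delta_n(\pi/2)\to\sqrt2>\delta$. Since $\Delta_n(s)\to0$ as $s\to0$, for almost all $n$ there is a number $s_n$ of the form $2^{-j}\pi$ such that
\[ \Delta_n(s_n)<\delta\le\Delta_n(2s_n). \]
Choose a copy $Y$ at angle $(s_n)$ with $\|Y-X\|_2\le\delta$. Then $Z=\beta Y$ is a copy at angle $(-s_n)$, and $\|Z-X\|_2\le\delta$.

Let $T$ and $D$ be as in Lemma \ref{D}, and put $\xi=T^k1$. The vector $D1=Y-Z$ is odd, and $q^kD\xi=T^kD1$. By Lemma \ref{odd},
\[ \|D\xi\|_2\le2\delta\,(\kappa_1/|q|)^k. \]
Since $1-T^k\le k(1-T)$, we also have $\tau(|\xi|)\ge\tau(\xi)\ge1-2k\delta^2\ge\frac12$. Write $\xi=v|\xi|$ with $v\in\PP$ unitary. Then Lemma \ref{D} gives
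\[ \tfrac12\|Dv\|_2\le\|D\xi\|_2+2\big\||\xi|-\tau(|\xi|)\big\|_2\le C\delta\,(\kappa_1/|q|)^k. \]
For a suitable choice of $k$, we get $\|Y-vZv^*\|_2=\|Dv\|_2\le\delta/2$. Lifting $v$ to a sequence of unitaries, we obtain $\lim\Delta_n(2s_n)\le\delta/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(i)]
By Proposition \ref{lower} and \eqref{Schwarz}, $|q|\le\rho(|q'|)\le|q'|$. If $\lim\dim\KK_n<\infty$, then $\rho$ vanishes near $0$ by Proposition \ref{small r}. By \eqref{convex} it then vanishes on $(0,1)$, which contradicts $\rho(|q'|)\ge|q|>0$.
\end{proof}

\subsection{Straightening the system}

We now add the hypotheses of part (ii). Then $m=1$ and $|q|=|q'|=\rho(|q'|)$. The function $\rho(r)/r$ is at most $1$, is logarithmically convex in $\log r$, and equals $1$ at an interior point. Therefore
\begin{equation}\label{equality}
\rho(r)=r\quad\text{for}\quad0<r<1.
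\end{equation}
We use this to show that, up to unitary conjugacy, the deformation moves $X$ along a great circle. Let $\Delta(s)=\lim\Delta_n(s)$; this distance is attained by a copy at angle $s$.

\begin{lemma}\label{speed}
For $0<s\le\pi/2$, there is a copy $Y$ at angle $s$ with $(Y,X)\ge\cos s$.
\end{lemma}

\begin{proof}
First let $s$ be small enough that $\cos s>q_1$, and let $Y$ be any copy at angle $s$. By Proposition \ref{bimodule}(b) and \eqref{equality}, $T_{Y,X}$ has a unit eigenvector $\xi$ with eigenvalue $\cos s$ in the Hilbert space ultraproduct. It is regular, since $\cos s>\kappa$. By Lemma \ref{D}(a), $\|D\xi\|_2\le s$.

After conjugating $Y$ by the unitary polar part of $\xi$, we may assume that $\xi\ge0$. By Lemma \ref{D}(c), $\xi=1+\zeta$ with $\zeta=\zeta^*$ and $\|\zeta\|_2\le Cs$. Hence $\|Y-X\|_2=\|D\xi-D\zeta\|_2\le Cs$. Now
\[ D\xi=(Y-X)+(Y-X)\zeta+[X,\zeta], \]
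and the last term is skew-adjoint. Taking self-adjoint parts, we obtain
\begin{equation}\label{step}
Y-X=A+A',\qquad\|A\|_2\le s,\qquad\|A'\|_1\le Cs^2.
\end{equation}

Now let $s$ be arbitrary. For large $k$, take $Y$ as in \eqref{step} at angle $s/k$. Then $Y'=\Theta_Y^kX$ is a copy at angle $s$. By telescoping, $Y'-X$ is the sum of a term of $L^2$-norm at most $s$ and a term of $L^1$-norm at most $Cs^2/k$. Pairing with $Y'-X$, which is bounded by $2R$, gives
\[ \|Y'-X\|_2^2\le s\|Y'-X\|_2+Cs^2/k. \]
Letting $k\to\infty$, we find that $\Delta(s)\le s$. Finally, the spherical distance $2\arcsin(\Delta(s)/2)$ is subadditive in $s$. So it is at most $2k\arcsin(s/2k)$ for every $k$, and hence at most $s$.
\end{proof}

In the next lemma, $\LL_j\subset L^2(\tilde M)$ refers to $e=f=e_1$, so that $j$ counts the letters in $\KK\otimes e_2$.

\begin{lemma}\label{linear}
There are tuples $Z^n\in\OO(\pi/2)$ whose $\|\cdot\|_2$-distance from $(\LL_1)^d$ tends to $0$.
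\end{lemma}

\begin{proof}
Take $Y$ from Lemma \ref{speed} with $s=\pi/4$, and put $Z=\Theta_YY$. Then $(Y,X+Z)\ge\sqrt2$, while $(X,Z)=0$ by \eqref{right angle}. As all three are unit vectors,
\[ Y=(X+Z)/\sqrt2. \]
The copies $Y$ and $\beta Y$ are also orthogonal, by \eqref{right angle}. This says that $(Z,\beta Z)=-1$, so $Z$ is odd and has no component in $\LL_0$.

Since $T_{Z,X}=0$, we have $T_{Y,X}=T_X/\sqrt2$ on $\DD$. Lemma \ref{D}(b) with $\xi=1$ now gives $T_XY=qY$. It also gives $T_XX=qX$, and so $T_XZ=qZ$. But by Proposition \ref{bimodule}(a) and \eqref{Schwarz}, the limiting norm of $T_X$ on $\bigoplus_{j\ge2}\LL_j$ is at most $q^2<|q|$. So $Z$ has no component there either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(ii)]
Write the tuple of Lemma \ref{linear} as $Z=w\iota_2(X)w^*$, where $w\in\Gamma_{12}$, $w^*w=\iota_2(p)$ and $ww^*=p$. We will factor $w$ by introducing a third direction.

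Let $f_\phi=\cos\phi\,e_2+\sin\phi\,e_3\in\R^3$. Let $w_\phi$ and $Z_\phi$ be the images of $w$ and $Z$ under the embedding induced by $e_1\mapsto e_1$, $e_2\mapsto f_\phi$. By Lemma \ref{linear}, $(Z_\phi,Z_\psi)\to\cos(\phi-\psi)$. The partial isometry $v=w_0^*w_{\pi/4}$ has $\|v\|_2=1$, and for $T=T_{\iota_{f_0}X,\iota_{f_{\pi/4}}X}$ we have
\[ (Tv,v)=(Z_0,Z_{\pi/4})\to1/\sqrt2. \]
By Proposition \ref{bimodule}(a) and \eqref{Schwarz}, the limiting norm of $T$ is at most $1/\sqrt2$ on $L^2(\Gamma_{23})$, and at most $|q|/\sqrt2$ on its complement. Hence $\|v-E_{23}v\|_2\to0$. The same holds for $v'=w_{\pi/4}^*w_{\pi/2}$, and therefore for $vv'=w^*w_{\pi/2}$.

From here on we use the vacuum trace in place of $\tau$, so that $\|w\|_2=\sqrt t$. We have shown that $\|E_{23}(w^*w_{\pi/2})\|_2=(1-o(1))\sqrt t$. Since $w_{\pi/2}\in\Gamma_{13}$, Lemma \ref{triangle} yields
\[ 1-o(1)\le\|F_{w^*}\|\le\sqrt t. \]
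Thus $t\to1$.

\medskip

Write $\approx$ for equality up to $o(1)$ in $\|\cdot\|_2$. Since $\|F_{w^*}\|\to1$, there are unit vectors $\xi,\eta\in L^2(M)$ with $w^*\iota_1(\xi)\approx\iota_2(\eta)$. In particular $p\xi\approx\xi$, so this remains true if $w$ is extended to a unitary. By the Powers--St\o rmer inequality, $\iota_1(|\xi|)\approx\iota_2(|\eta|)$. The inner product of these two vectors is the product of their traces, so $|\xi|\approx1\approx|\eta|$. We may therefore replace $\xi$ and $\eta$ by unitaries $u_1$ and $u^*$ in $M$. Then $w\approx\iota_1(u_1)\iota_2(u)$, and
\[ \iota_2(uXu^*)\approx\iota_1(u_1)^*Z\,\iota_1(u_1). \]
The right-hand side is asymptotically in $(\LL_1)^d$, because $\LL_1$ is an $\iota_1(M)$-bimodule. Hence $uXu^*\approx(x(k_j))_j$, where $k_j\in\KK$ is the degree-one component of $uX_ju^*$. Note that $\|k_j\|\le R$.

The operator $G$ of Lemma \ref{average} satisfies $\Tr G\to1$ and
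\[ \|G\|\le\|G\|_{HS}\le\Big\|\frac1d\sum_jX_j\otimes X_j\Big\|_2\le\sigma(X)\to0. \]
By that lemma, $\|T_{uXu^*}y-(q_n')^Ny\|_2\to0$ uniformly for $\|y\|_\infty\le1$. Taking $y=uX_ju^*$ gives $T_XX=q'X$ in the limit. Since also $T_XX=qX$, we conclude that $q=q'$.
\end{proof}

\section{Passage to ultrapowers}\label{ultrapowers}

It remains to transfer the standard generators across an isomorphism of ultrapowers and to apply Theorem \ref{local}.

Suppose that $\theta\colon\Gamma_q(\HH)^\U\to Q^\U$ is an isomorphism, and that $X$ is a $(q,\e)$-system in $\Gamma_q(\HH)$. Conditions (S1)--(S3) pass to ultralimits, so $\theta(X)$ is a $(q,\e)$-system in $Q^\U$. Lift it to self-adjoint tuples $X^i$ in $Q$ which are bounded by $R$. Then
\begin{equation}\label{transfer}
X^i\text{ is a }(q,2\e)\text{-system in }Q\text{ for $\U$-almost every }i.
\end{equation}
This is clear for (S3). If (S1) or (S2) failed, witnesses $y_i$ of norm one would define an element of $Q^\U$ violating the same condition for $\theta(X)$.

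\begin{proof}[Proof of Theorem \ref{Main2}]
We may assume that $\gamma$ is small in terms of $q_0$ and $q_1$. Let $\e\le q_0/2$ be given by Theorem \ref{local} for the data $q_0/2$ and $\gamma$. By Proposition \ref{existence}, there is a $d$ for which the standard $d$-tuple is a $(q,\e/2)$-system with $\|T_X-q^N\|\le\gamma$, for every $|q|\le q_1$.

Combine Proposition \ref{existence}, \eqref{transfer} and Theorem \ref{local}(i). They give a $d_1\ge d$ such that, whenever $|q|\ge q_0/2$ and $\dim\HH\ge d_1$, an equivalence $\Gamma_q(\HH)\equiv\Gamma_{q'}(\KK)^t$ forces $|q'|\ge|q|-\e$. They also give a $d_0\ge d_1$ such that $\dim\HH\ge d_0$ forces $\dim\KK\ge d_1$. Amplification commutes with ultrapowers, so we also have $\Gamma_{q'}(\KK)\equiv\Gamma_q(\HH)^{1/t}$. Under the hypotheses of the theorem, it follows that $\big||q|-|q'|\big|\le\e$. Exchanging the two algebras if necessary, we may assume $t\le1$.

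Now apply Theorem \ref{local}(ii) to the lifts $X^i$ of the standard $d$-tuple. We obtain $t\ge1-\gamma$ and $|q-q'|\le\gamma$, together with a unitary $u=(u_i)$ in $M^\U$, where $M=\Gamma_{q'}(\KK)$. Use $u\theta(\cdot)u^*$ to identify $\Gamma_q(\HH)^\U$ with a corner of $M^\U$. Let $S$ be the ultrapower of $q^N$ on the $L^2$-space of this corner, extended by $0$. Let $S'$ be the ultrapower of $(q')^N$ on $L^2(M^\U)$. Then
\[ \|(S-S')y\|_2\le2\gamma\|y\|_\infty\quad\text{for }y\in M^\U. \]
The eigenspaces $V=\ker(S-q)$ and $V'=\ker(S'-q')$ are the complexified Hilbert space ultrapowers of $\HH$ and $\KK$. On both of them $\|y\|_\infty\le C\|y\|_2$. So every unit vector $y\in V$ satisfies $\|(S'-q')y\|_2\le C\gamma$. The rest of the spectrum of $S'$ is at distance at least $q_0(1-q_1)/2$ from $q'$. As $\gamma$ is small, the orthogonal projection from $V$ to $V'$ is injective. The same is true in the other direction. Hence $\dim\HH$ and $\dim\KK$ are either finite and equal, or both infinite.

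When $\dim\HH=\infty$ we may let $\gamma\to0$, which gives $q'=q$ and $t=1$. The last assertion follows, since every interpolated free group factor is an amplification of some $\Gamma_0(\KK)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $d(q)$ be the integer given by Theorem \ref{Main2} for $q_0=q_1=|q|$ and $\gamma=\frac12$, and put $M=\Gamma_q(\HH)$. For any ultrafilter $\U$, the fundamental group of $M^\U$ consists of those $t$ for which $(M^t)^\U\cong M^\U$. By Theorem \ref{Main2} it is contained in $[\frac12,2]$. A bounded subgroup of $\R_+$ is trivial.

If $M\equiv\Gamma_q(\KK)^t$, then $\dim\KK=\dim\HH$ by Theorem \ref{Main2}. So $t$ lies in the fundamental group of some $M^\U$, and $t=1$. The converse is obvious. Finally, if $P\equiv M$ and $P^t\cong P$, then $M^t\equiv P^t\cong P\equiv M$, and again $t=1$.
\end{proof}

\end{document}
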